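\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathsf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tN}{\tilde N}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ha}{\mathbf{(H_1)}}
\newcommand{\Hb}{\mathbf{(H_2)}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{\textbf{Chaotic stationary solutions of the mean-field\\ random Lotka--Volterra equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the self-consistent Gaussian driven equation which describes one species in a large Lotka--Volterra community with independent random interactions of strength $\sigma$ and immigration rate $\lambda$. It has been predicted that this equation has a chaotic stationary state when $\sigma>\sqrt2$. We prove that such a state exists for small $\lambda$, under an explicit condition that rules out unbounded growth, whereas every stationary solution is static when $\sigma\le\sqrt2$. Its correlations relax exponentially and its Lyapunov exponent is positive. We then let $\lambda\to0$. We show that the whole relaxation takes place on the time scale $\log(1/\lambda)$, and that the limit points are non-static solutions of the reflected equation proposed by Arnoulx de Pirey and Bunin.
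\end{abstract}

\noindent\textit{AMS classification (2020)}: 60G10, 60G15, 60H10, 92D40.

\section{Introduction}

A community made of many species can keep fluctuating although its environment is constant. Since the work of May \cite{May}, this is usually studied by drawing the interactions at random. The reference model is the Lotka--Volterra system
\begin{equation}\label{LV}
\dot N^i=N^i\Big(1-N^i-\sum_{j\ne i}\alpha_{ij}N^j\Big)+\lambda,\qquad i=1,\dots,M,
\end{equation}
where the $\alpha_{ij}$ are independent with mean $\mu/M$ and variance $\sigma^2/M$, and $\lambda>0$ is an immigration rate. When $M\to\infty$, dynamical mean-field theory (see \cite{RBBC,APB}) replaces \eqref{LV} by an equation for one typical species,
\begin{equation}\label{eq}
\dot N_t=N_t(h_t-N_t)+\lambda,
\end{equation}
in which the growth rate $h$ is a Gaussian process whose law is fixed by the solution itself:
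\begin{equation}\label{closure}
\E h_t=1-\mu\,\E N_t,\qquad \Cov(h_t,h_s)=\sigma^2\,\E[N_tN_s].
\end{equation}
Our subject is the stationary regime of this non-Markovian equation.

Its time-independent solutions are explicit, and for small $\lambda$ they lose their stability at $\sigma=\sqrt2$ (see \cite{Bunin,Galla}, and \cite{OD} for the replicator model). Above this value, Roy, Biroli, Bunin and Cammarota \cite{RBBC} solved \eqref{eq}--\eqref{closure} numerically and found a chaotic stationary state, whose covariance decreases to a plateau. Arnoulx de Pirey and Bunin \cite{APB} argued that this state evolves on the single time scale $\log(1/\lambda)$, and derived a limit equation with two reflecting barriers. Their derivation assumes that the state exists and that its rescaled covariance has a regular limit, which they check numerically. The mathematical results known to us concern the equilibria of \eqref{LV} when the interactions are weak enough (see \cite{CMN,AHMN,GHN} and the survey \cite{survey}). To our knowledge, even the existence of one time-dependent stationary solution of \eqref{eq}--\eqref{closure} has remained open. In the neural network of \cite{SCS}, a unit is a linear filter of its input and the stationary covariance solves an ordinary differential equation. No such reduction is available here.

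We prove that the chaotic state exists, that the threshold $\sqrt2$ is sharp, and that the logarithmic time scale is correct. A direct use of a fixed point theorem meets two obstacles: the fixed point could be periodic, and it could be the unstable static solution. To remove the first one, we show that \eqref{eq} maps nonincreasing covariances to nonincreasing covariances. This rests on a cancellation of the Karlin--McGregor type \cite{KM}. To remove the second one, we add a small independent noise to $h$ and prove a stability inequality which survives when the noise is switched off. It is a version, in the frequency variable, of the classical lower bound for a principal eigenvalue obtained by symmetrization (compare \cite{DV}). The same inequality later excludes time scales longer than $\log(1/\lambda)$.

The results are stated in Section \ref{sec:main}. Section \ref{sec:driven} deals with \eqref{eq} when $h$ is given, and Section \ref{sec:stab} with the stability inequality. The chaotic state is constructed in Section \ref{sec:exist}, and its correlations and Lyapunov exponent are studied in Section \ref{sec:prop}. Section \ref{sec:limit} treats the limit $\lambda\to0$. The Appendix collects some Gaussian formulas and a lemma on reflected paths.

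\section{Framework and main results}\label{sec:main}

We begin with some notation. The parameters satisfy $\mu>0$, $\sigma>0$ and $0<\lambda\le1$. The letter $Z$ stands for a standard Gaussian variable, $\|\cdot\|_p$ for the norm of $L^p(\PP)$, and $K$ for positive constants whose value may vary. If $X$ is a stationary $L^2$-continuous process, real or complex and not necessarily centered, $\Sp_X$ is the measure defined by $\E[X_t\overline{X_0}]=\int e^{i\omega t}\,\Sp_X(d\omega)$.

For a stationary Gaussian process $h$, we write $a$ for its mean, $C(\tau)=\Cov(h_0,h_\tau)$ and $\Sp=\Sp_{h-a}$. We decompose
\begin{equation}\label{decomp}
h_t=a+z+\eta_t,
\end{equation}
where $z$ is centered with variance $\Sp(\{0\})$, and $\eta$ is independent of $z$ with covariance $c=C-\Sp(\{0\})$. If $C$ is nonincreasing on $\R_+$, then $\Sp(\{0\})=C(\infty)$ and $c$ decreases to $0$.

\begin{definition}
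A \emph{stationary solution} is a stationary process $(N_t,h_t)_{t\in\R}$ with continuous paths such that $N>0$, $h$ is Gaussian, and \eqref{eq}--\eqref{closure} hold. It is \emph{static} if $C$ is constant. It is \emph{fluctuating} if $C$ is nonincreasing on $\R_+$ and not constant.
\end{definition}

In a static solution, $h$ does not depend on time and $N=\Phi_\lambda(h)$, where
$$\Phi_\lambda(b)=\tfrac12\big(b+\sqrt{b^2+4\lambda}\big).$$
Following the criterion of \cite{OD,RBBC}, we call it \emph{stable} if $\sigma^2\,\E[\Phi_\lambda'(h_0)^2]\le1$. Set $w(y)=\E[(Z-y)_+^2]$. We shall use two assumptions.

\medskip
\noindent$\Ha$: There exists $y\ge0$ such that $\displaystyle\sigma\sqrt{w(y)}+\frac{\sigma^2y^2}{4\mu}<1$.

\medskip
\noindent$\Hb$: No static solution is stable.

\begin{remark}
Some condition like $\Ha$ is expected to be necessary, since abundances diverge when $\sigma$ is too large compared with $\mu$ \cite{Bunin,RBBC}. We use it only to bound $C(0)$. It holds on an interval $0<\sigma<\sigma_*(\mu)$. Since $w(0)=1/2$ and $w'(0)<0$, we have $\sigma_*(\mu)>\sqrt2$ for every $\mu>0$. Moreover $\sigma_*(\mu)\to\infty$ as $\mu\to\infty$. The values $(\mu,\sigma)=(4,2)$ simulated in \cite{RBBC} satisfy $\Ha$ with $y=1$, because $w(1)<0.08$.
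\end{remark}

\begin{theorem}\label{th:exist}
\begin{enumerate}
\item Assume $\Ha$ and $\Hb$. Then there exists a fluctuating solution.
\item Assume $\Ha$ and $\sigma>\sqrt2$. Then there exists $\lambda_0>0$ such that $\Hb$ holds for every $\lambda\le\lambda_0$.
\item If $\sigma\le\sqrt2$, then every stationary solution is static, whatever $\mu$ and $\lambda$.
\end{enumerate}
\end{theorem}

We now explain in which sense these solutions are chaotic. Set $\tN=\lambda/N$ and $D=N+\tN$. The response of $N_t$ to a change of $h_s$ is
\begin{equation}\label{chi}
\chi(t,s)=N_t\exp\Big(-\int_s^tD_r\,dr\Big)\one_{\{s\le t\}}.
\end{equation}
Suppose that the logarithms of the abundances at time $0$ receive independent infinitesimal centered perturbations. In mean-field theory, the covariance $G$ of the resulting variation of $N$ solves the Volterra equation
\begin{equation}\label{tangent}
G(t,t')=\E[\chi(t,0)\chi(t',0)]+\sigma^2\int_0^t\!\!\int_0^{t'}\E[\chi(t,s)\chi(t',s')]\,G(s,s')\,ds'ds .
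\end{equation}
As in \cite{SCS}, the \emph{Lyapunov exponent} is $\Lambda=\limsup_{t\to\infty}\frac1{2t}\log G(t,t)$.

\begin{theorem}\label{th:chaos}
For every fluctuating solution, $C(\tau)-C(\infty)$ decays exponentially and $\Lambda>0$.
\end{theorem}

The limit $\lambda\to0$ is described by means of the following notion.

\begin{definition}
A \emph{reflection} of a locally integrable function $k$ is a locally absolutely continuous function $Y:\R\to[-1,0]$ such that $\dot Y=k-u+\tilde u$ a.e., where $u\ge0$ vanishes outside $\{Y=0\}$ and $\tilde u\ge0$ vanishes outside $\{Y=-1\}$. Since $\dot Y=0$ a.e. on these two sets, $u=k\one_{\{Y=0\}}$ and $\tilde u=-k\one_{\{Y=-1\}}$ a.e.
\end{definition}

\begin{theorem}\label{th:limit}
Assume $\Ha$ and $\sigma>\sqrt2$. Let $\lambda_n\to0$ and $L_n=\log(1/\lambda_n)$, and let $(N^n,h^n)$ be any fluctuating solution for $\lambda_n$, with covariance $C_n$. Then the following holds along a subsequence.
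\begin{enumerate}
\item $C_n(L_n\,\cdot)$ converges uniformly on $\R$ to a continuous function $\hat C$, which is not constant.
\item The process $(L_n^{-1}\log N^n_{L_ns},\,N^n_{L_ns},\,h^n_{L_ns})_{s\in\R}$ converges, in the sense of finite-dimensional distributions, to a stationary process $(Y,\hat N,\hat h)$. Here $\hat h$ is Gaussian with covariance $\hat C$, $Y$ is the reflection of $\hat h$, and
\begin{equation}\label{limiteq}
\hat N_s=\hat h_s\one_{\{Y_s=0\}},\qquad \E\hat h_0=1-\mu\,\E\hat N_0,\qquad \hat C(s)=\sigma^2\,\E[\hat N_0\hat N_s].
\end{equation}
\item The fraction of abundant species satisfies May's bound $\sigma^2\,\PP(Y_0=0)\le1$. Almost surely, $Y$ spends a positive fraction of time in each of the sets $\{0\}$, $(-1,0)$ and $\{-1\}$.
\end{enumerate}
\end{theorem}

Since this applies to every sequence of fluctuating solutions, we get at once the next statement.

\begin{corollary}
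Assume $\Ha$ and $\sigma>\sqrt2$. There exists $K$ such that, for all small $\lambda$, every fluctuating solution satisfies $C(0)-C(\infty)\ge1/K$, and the first time at which $C-C(\infty)$ falls to half of its initial value lies between $K^{-1}\log(1/\lambda)$ and $K\log(1/\lambda)$.
\end{corollary}

\begin{remark}
System \eqref{limiteq} is the one proposed in \cite[Section IV]{APB}, and Theorem \ref{th:limit} shows in particular that it has a non-static solution. All our results concern the mean-field equation; we do not derive it from \eqref{LV}. We do not prove that the fluctuating solution is unique, nor that it attracts the solutions of the initial value problem. It is also argued in \cite{APB} that May's bound is strict, whereas we only obtain the weak inequality.
\end{remark}

\section{The equation driven by a given Gaussian process}\label{sec:driven}

In this section we disregard \eqref{closure}. The aim is Proposition \ref{prop:mono}, on the monotonicity of covariances. In the variable $x=\log N$, equation \eqref{eq} reads
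\begin{equation}\label{logeq}
\dot x=h-N+\tN=h-e^x+\lambda e^{-x},
\end{equation}
so that the noise is additive and the drift is strictly dissipative. Cohen and Panloup \cite{CP} treat such equations when the drift is Lipschitz continuous. We use their contraction argument in the next lemma and, later on, their scheme of obtaining stationary solutions as weak limits of stationary approximations with uniformly bounded moments.

Let $\cE$ be the separable Banach space of continuous functions $h$ on $\R$ such that $h_t/(1+|t|)\to0$ at infinity, with the norm $\sup_t|h_t|/(1+|t|)$. Continuous stationary Gaussian processes have their paths in $\cE$.

\begin{lemma}\label{lem:flow}
For $h\in\cE$, equation \eqref{eq} has exactly one positive solution $N=N(h)$ on $\R$. The map $h\mapsto N(h)$ is increasing and commutes with time shifts. We have $\tN(h)=N(-h)$ and
\begin{equation}\label{pathbound}
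N_t\le4+\sup_{[t-1,t]}|h|.
\end{equation}
Moreover, $h\mapsto N_t(h)$ is of class $\mathcal C^2$ on $\cE$. Its first derivative has kernel $\chi(t,\cdot)$, and its second derivative has a kernel $\chi_2(t;s,s')$, supported by $\{s,s'\le t\}$, such that
\begin{equation}\label{chibound}
\chi(t,s)\le N_te^{-2\sqrt\lambda(t-s)},\qquad|\chi_2(t;s,s')|\le2\chi(t,s\wedge s').
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{logeq}, if $N$ is a solution for $h$, then $\tN$ is a solution for $-h$. Consider a solution on $[t-1,t]$ and set $B^2=2+\sup_{[t-1,t]}h^2$. Then $\dot N\le(B^2-N^2)/2$, so $u=N-B$ satisfies $\dot u\le-u^2/2$ as long as it is positive. Hence $u_t\le2$, which gives \eqref{pathbound}. The same bound for $\tN$ shows that $|x_t|$ grows at most logarithmically.

The derivative of the drift in \eqref{logeq} is $-D\le-2\sqrt\lambda$, so two solutions approach each other at rate $2\sqrt\lambda$. Therefore the solutions started from $x=0$ at time $-j$ converge as $j\to\infty$, and the limit is the only solution on $\R$. For $h,h'\in\cE$,
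$$x_t(h')-x_t(h)=\int_{-\infty}^te^{-\int_s^t\bar D}\,(h'_s-h_s)\,ds,$$
where $\bar D_r$ is the mean of $e^x+\lambda e^{-x}$ between $x_r(h)$ and $x_r(h')$. This proves monotonicity and, by dominated convergence, the formula for the first derivative. Differentiating \eqref{chi}, we find for $s,s'\le t$
$$\chi_2(t;s,s')=\chi(t,s)\Big(e^{-\int_{s'}^tD}-\int_{s\vee s'}^t(N_r-\tN_r)\,e^{-\int_{s'}^rD}\,dr\Big).$$
As $|N-\tN|\le D$, each term in the parenthesis is at most $\exp(-\int_{s'}^{s\vee s'}D)$ in absolute value. This gives \eqref{chibound}.
\end{proof}

The kernel $\chi$ has a useful interpretation. Start at time $s$ two independent clocks, which ring at rates $N_t$ and $\tN_t$. Then $\chi(\cdot,s)$ is the density of the time of the first ring, on the event that this ring comes from the first clock. Setting $\pi_s=\int_s^\infty\chi(t,s)\,dt$, we deduce that $\pi_s(h)$ is nondecreasing in $h$ and that
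\begin{equation}\label{clock}
\pi_s(h)+\pi_s(-h)=1,\qquad\int_r^\infty\chi(t,s)\,dt\le e^{-\int_s^rD}\quad(r\ge s).
\end{equation}

Now let $h$ be a continuous stationary Gaussian process and $N=N(h)$. Then $(N,h)$ is stationary, $\int\E\chi(0,s)\,ds=\E\pi_0$, and $N_0$ and $\tN_0$ have moments of all orders by \eqref{pathbound}. The time derivatives of $\log N$ and $N^{p-1}$ have mean zero, which yields
\begin{equation}\label{moments}
\E N_0=a+\E\tN_0,\qquad\E N_0^2=\E[h_0N_0]+\lambda,\qquad\|N_0\|_p\vee\|\tN_0\|_p\le\|h_0\|_p+1\quad(p\ge2).
\end{equation}
For the last bound, $\E N_0^p=\E[h_0N_0^{p-1}]+\lambda\E N_0^{p-2}$ and H\"older's inequality give $\|N_0\|_p^2\le\|h_0\|_p\|N_0\|_p+\lambda$, and the same holds for $\tN$. Note that this bound is uniform in $\lambda$.

We say that $h$ is \emph{regular} if $C(0)-C(\tau)\le K\tau^2$ for all $\tau$. Then $C$ is of class $\mathcal C^2$ with bounded derivatives. Since $\dot N_0\in L^2$, the process $h$ is regular in every stationary solution. If in addition $C$ is nonincreasing on $\R_+$, then $i\omega\,\Sp(d\omega)$ has the integrable Fourier transform $C'$, so $\Sp$ has a density on $\R\setminus\{0\}$.

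\begin{prop}\label{prop:mono}
Let $h$ be regular, with $C$ nonincreasing on $\R_+$. Then $F(\tau)=\E[N_0N_\tau]$ is nonincreasing on $\R_+$. More precisely, for every Borel function $\varphi\ge0$,
\begin{equation}\label{odd}
\int_0^\infty\varphi(\tau)|F'(\tau)|\,d\tau=\int_0^\infty|C'(u)|\;\E\Big[\int_0^u\!dt\int_u^\infty\!dt'\,\varphi(t'-t)\,\chi(t,0)\chi(t',u)\Big]du .
\end{equation}
\end{prop}

\begin{proof}
We apply the interpolation formula \eqref{interp} of the Appendix to the pairs $(h,h_{\cdot+\delta})$ and $(h,h)$, divide by $\delta$, and let $\delta\to0$. The interpolating pairs converge in law to $(h,h)$. By \eqref{chibound} and Lemma \ref{lem:gauss}(a),
$$F'(\tau)=\iint\E[\chi(0,s)\chi(\tau,s')]\,C'(s'-s)\,ds\,ds'.$$
Let $\tau>0$. On the quadrant $\{s,s'\le0\}$,
$$\chi(0,s)\chi(\tau,s')=N_0N_\tau\,e^{-\int_0^\tau D}\,e^{-\int_s^0D}\,e^{-\int_{s'}^0D}$$
is symmetric in $(s,s')$, whereas $C'(s'-s)$ is antisymmetric. So this quadrant contributes nothing. There remains the region $s<0<s'<\tau$, where $C'(s'-s)\le0$. Hence $F'(\tau)\le0$. Formula \eqref{odd} follows from stationarity and the change of variables $t=-s$, $u=s'-s$, $t'=\tau-s$.
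\end{proof}

\section{A stability inequality}\label{sec:stab}

The proposition below says that a self-consistent covariance can have a long plateau only if the community is stable with respect to slow perturbations. For each $n$, we are given $\lambda_n\in(0,1]$, a length $\ell_n$, and a regular process $h^n$ with mean $a_n$, spectral measure $\Sp_n$ and covariance $C_n$ nonincreasing on $\R_+$. We let $N^n$ be the associated solution of \eqref{eq}. A bar denotes the average over $[0,\ell_n]$.

\begin{prop}\label{prop:stab}
Assume that
\begin{itemize}
\item[(i)] $\Sp_n\ge\sigma^2\Sp_{N^n}$, and the density of $\Sp_n$ is positive a.e. on $(0,\infty)$;
\item[(ii)] $a_n\to a$, $\sup_nC_n(0)<\infty$, $\inf_nC_n(\infty)>0$, and $C_n(s\ell_n)\to v$ for every $s>0$;
\item[(iii)] $\ell_n/\log(2/\lambda_n)\to\infty$;
\item[(iv)] $\bar N^n-\psi(\bar h^n)\to0$ in probability, for some Lipschitz function $\psi$.
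\end{itemize}
Then $\sigma^2\,\E[\psi'(a+\sqrt v\,Z)^2]\le1$.
\end{prop}

\begin{proof}
We omit the index $n$. Let $I=[1/\ell,2/\ell]$, and let $f$ be a strictly positive version of the density of $\Sp$ on $I$. Write $h=\zeta+\xi$, where $\xi$ is the part of $h$ with frequencies in $I\cup(-I)$. The processes $\zeta$ and $\xi$ are independent. By (ii), the image of $\Sp$ under $\omega\mapsto\ell\omega$ converges vaguely to $v\delta_0$, so that $\Var\xi_0\to0$.

\medskip\noindent\textbf{Step 1: Projection on the first chaos.}
Given $\zeta$, the projection of $N_t$ on the first chaos of $\xi$ is $N^{(1)}_t=\int\E[\chi(t,s)\,|\,\zeta]\,\xi_s\,ds$, and $\Sp_N\ge\Sp_{N^{(1)}}$ (Lemma \ref{lem:gauss}(b)). Introduce the stationary processes
$$A_\omega(t)=\int\E[\chi(t,s)\,|\,\zeta]\,e^{-i\omega(t-s)}ds .$$
Then $\E[N^{(1)}_tN^{(1)}_0]=\int_{I\cup(-I)}e^{i\omega t}\,\E[A_\omega(t)\overline{A_\omega(0)}]\,\Sp(d\omega)$. By (i), every Borel function $g\ge0$ therefore satisfies
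$$\int g\,d\Sp\ge\sigma^2\int_If(\omega)\int g(\omega+\nu)\,\Sp_{A_\omega}(d\nu)\,d\omega .$$
Let $B_\omega(t)$ be the average of $A_\omega$ over $[t,t+\ell]$, so that $\Sp_{B_\omega}\le\Sp_{A_\omega}$. The choice $g=\one_I/f$ gives
\begin{equation}\label{step1}
|I|\ge\sigma^2\int_I\int W(\omega,\nu)\,\Sp_{B_\omega}(d\nu)\,d\omega,\qquad W(\omega,\nu)=\one_I(\omega+\nu)\min\Big(2,\frac{f(\omega)}{f(\omega+\nu)}\Big).
\end{equation}

\medskip\noindent\textbf{Step 2: The response hardly depends on $\omega$.}
We have $B_\omega(0)=\E[\beta_\omega\,|\,\zeta]$, where
$$\beta_\omega=\frac1\ell\int_0^\ell\!ds\int_s^\ell\chi(t,s)e^{-i\omega(t-s)}dt+\frac1\ell\int_{-\infty}^0e^{-\int_s^0D}e^{i\omega s}ds\int_0^\ell\chi(t,0)e^{-i\omega t}dt .$$
Fix $\delta\in(0,1)$ and set $e_s=\exp(-\int_s^{s+\delta\ell}D)$. By \eqref{logeq},
$$\frac1\ell\int_0^{\delta\ell}D\ge\frac1\ell\Big|\int_0^{\delta\ell}h\Big|-\frac{|x_0|+|x_{\delta\ell}|}\ell .$$
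The first term on the right converges in law to $\delta|a+\sqrt vZ|$, and $v>0$. The second one tends to $0$ in $L^1$ by (iii) and \eqref{moments}, because $|x|\le\log(1/\lambda)+D$. Since $\ell\to\infty$, it follows that $\|e_0\|_2\to0$.

Let $0\le\omega\le2/\ell$. By \eqref{clock}, for $s\le(1-\delta)\ell$ the inner integral in the first term of $\beta_\omega$ differs from $\pi_s$ by at most $2\delta+2e_s$. Hence this first term differs from $\bar\pi$ by at most $4\delta+2\bar e$. For $\omega\in I$, the second term is at most $\delta+2e_{-\delta\ell}$ in modulus. To see this, split the integral in $s$ at $-\delta\ell$ and integrate by parts on $(-\infty,-\delta\ell]$, where $s\mapsto\exp(-\int_s^0D)$ is increasing. For $\omega=0$, the second term is nonnegative and $\E\beta_0=\E\pi_0=\E\bar\pi$. As $\delta$ is arbitrary, we obtain
\begin{equation}\label{step2}
\sup_{\omega\in I}\|\beta_\omega-\bar\pi\|_2\to0,\qquad\|\beta_0-\bar\pi\|_1\to0 .
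\end{equation}

\medskip\noindent\textbf{Step 3: Symmetrization.}
Set $X_t=\E[\ell^{-1}\int_t^{t+\ell}\pi_s\,ds\,|\,\zeta]\in[0,1]$. By the spectral theorem for the shift group, $\int W(\omega,\nu)\,\Sp_X(d\nu)$ is the value at $X_0$ of a quadratic form on $L^2$ of norm at most $2$. So, by \eqref{step2}, replacing $\Sp_{B_\omega}$ by $\Sp_X$ in \eqref{step1} makes an error $o(|I|)$. Since $X$ is real, the measure $d\omega\,\Sp_X(d\nu)$ is invariant under $(\omega,\nu)\mapsto(\omega+\nu,-\nu)$. Moreover $\min(2,r)+\min(2,1/r)\ge2$ for all $r>0$. The unknown density $f$ thus disappears, and we get
\begin{equation}\label{step3}
1\ge\sigma^2\int(1-\ell|\nu|)_+\,\Sp_X(d\nu)-o(1).
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $g$ be smooth with compact support, and set $\Gamma_t=g(\ell^{-1}\int_t^{t+\ell}\zeta)$. By (ii), $\|\Gamma_{s\ell}-\Gamma_0\|_2\to0$ for every $s$. Integrating the square over $s\in[0,1]$ gives $\int\min(\ell^2\nu^2,1)\,\Sp_\Gamma(d\nu)\to0$. Let $\mathsf P\ge0$ be the spectral multiplier $(1-\ell|\nu|)_+$. Then $\|\mathsf P\Gamma_0-\Gamma_0\|_2\to0$, and the integral in \eqref{step3} equals
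$$\langle\mathsf PX_0,X_0\rangle\ge2\langle X_0,\mathsf P\Gamma_0\rangle-\langle\mathsf P\Gamma_0,\Gamma_0\rangle=2\E[\beta_0\,g(\bar h)]-\E[g(\bar h)^2]+o(1).$$
Here we used \eqref{step2}, the $\zeta$-measurability of $\Gamma_0$, and $\Var\xi_0\to0$.

Now $\beta_0$ is the derivative of $\bar N$ with respect to the variable $z$ of \eqref{decomp}. We integrate by parts in $z$, use (iv), which holds in $L^2$ by \eqref{moments}, and integrate by parts again:
$$\E[\beta_0\,g(\bar h)]=\E\Big[\bar N\Big(\frac{z\,g(\bar h)}{C(\infty)}-g'(\bar h)\Big)\Big]=\E[\psi'(\bar h)g(\bar h)]+o(1).$$
The Gaussian variable $\bar h$ converges to $a+\sqrt vZ$ in total variation. Hence
$$1\ge\sigma^2\,\E[(2\psi'g-g^2)(a+\sqrt vZ)],$$
and it remains to let $g$ approach $\psi'$ in $L^2$ of this Gaussian law.
\end{proof}

\section{Existence of fluctuating solutions}\label{sec:exist}

This section contains the proof of Theorem \ref{th:exist}. We first need moment bounds that do not depend on $\lambda$.

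\begin{lemma}\label{lem:apriori}
Assume $\Ha$. There exists $R=R(\mu,\sigma)$ such that, for every continuous stationary Gaussian process $h$ satisfying $a=1-\mu\,\E N_0$,
$$\E N_0\ge\frac1{1+\mu},\qquad\sigma^2\,\E N_0^2+1<\max(C(0),R).$$
In particular, every stationary solution satisfies $\sigma^2(1+\mu)^{-2}\le\Sp(\{0\})\le C(0)\le R$.
\end{lemma}

\begin{proof}
Set $m=\E N_0$, $r=\|N_0\|_2$ and $v=C(0)$. By \eqref{moments}, $m\ge a=1-\mu m$, which is the first bound. Take $y$ as in $\Ha$, and write $h_0\le a+y\sqrt v+(h_0-a-y\sqrt v)_+$. Then \eqref{moments} gives
$$r^2\le(1+y\sqrt v-\mu m)\,m+r\sqrt{v\,w(y)}+1\le r\sqrt{v\,w(y)}+\frac{(1+y\sqrt v)^2}{4\mu}+1 .$$
So $r\le\varrho(v)$, where $\varrho(v)$ is the positive root of the corresponding equation. The function $\varrho$ is nondecreasing. As $v\to\infty$, $\varrho(v)/\sqrt v$ tends to the positive root of $r^2=r\sqrt{w(y)}+y^2/(4\mu)$, which is less than $1/\sigma$ by $\Ha$. We choose $R$ such that $\sigma^2\varrho(v)^2+1<v$ for all $v\ge R$. For a stationary solution, $v=\sigma^2r^2$ and $\Sp(\{0\})\ge\sigma^2m^2$, whence the last statement.
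\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}.1]
\textbf{Step 1: Approximating solutions.}
For a constant $R'$ to be chosen, let $\mathcal K$ be the set of covariances $C$, nonincreasing on $\R_+$, such that $C(0)\le R$ and $C(0)-C(\tau)\le R'\tau^2$. It is convex, and compact for locally uniform convergence.

Let $m(a,C)=\E N_0$ when $h$ has mean $a$ and covariance $C\in\mathcal K$. This function is increasing in $a$ by Lemma \ref{lem:flow}, and continuous by Lemma \ref{lem:gauss}(a). Hence the equation $a+\mu m(a,C)=1$ has a unique root $a(C)$. It lies in $[1-\mu m(1,C),1]$, is bounded in terms of $R$ and $\mu$ by \eqref{moments}, and depends continuously on $C$. For $\varepsilon\in(0,1)$, set
$$\Psi_\varepsilon(C)(\tau)=\sigma^2\,\E[N_0N_\tau]+\varepsilon e^{-\tau^2},$$
where $h$ has mean $a(C)$ and covariance $C$. This covariance is nonincreasing on $\R_+$ by Proposition \ref{prop:mono}, and at most $R$ at the origin by Lemma \ref{lem:apriori}. Furthermore,
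$$\Psi_\varepsilon(C)(0)-\Psi_\varepsilon(C)(\tau)\le(\sigma^2\,\E\dot N_0^2+1)\,\tau^2,$$
and \eqref{moments} bounds $\E\dot N_0^2$ in terms of $R$ and $\mu$ only. So we may fix $R'$ such that $\Psi_\varepsilon$ maps $\mathcal K$ into itself. This map is continuous by Lemma \ref{lem:gauss}(a), and the Schauder--Tychonoff theorem provides a fixed point.

\medskip\noindent\textbf{Step 2: Identification of the limit.}
Choose $\varepsilon_n\to0$ such that the fixed points $C_n$ converge to some $C\in\mathcal K$. By continuity, $a=a(C)$ and $C$ define a stationary solution. Suppose that $C$ is a constant $v$. We check the assumptions of Proposition \ref{prop:stab} with $\lambda_n=\lambda$ and $\psi=\Phi_\lambda$.

Assumption (i) holds because $e^{-\tau^2}$ has a positive spectral density. Choose $\ell_n\to\infty$ so slowly that $C_n(0)-C_n(\ell_n^2)\to0$. Since $C_n(\infty)\ge\sigma^2(1+\mu)^{-2}$, (ii) and (iii) hold. The limit is static, so Lemma \ref{lem:gauss}(a) gives $\E|N^n_0-\Phi_\lambda(h^n_0)|\to0$. Also $\|h^n_t-\bar h^n\|_2\to0$ uniformly for $t\in[0,\ell_n]$, and $\Phi_\lambda$ is Lipschitz continuous. By stationarity, (iv) follows.

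The proposition then says that the static solution $(a,v)$ is stable, contrary to $\Hb$. Hence $C$ is not constant.
\end{proof}

For the second part, we use the following observation:
\begin{equation}\label{unstable}
\text{if $\sigma>\sqrt2$, $v>0$ and $v=\sigma^2\,\E[(a+\sqrt vZ)_+^2]$, then }\ \sigma^2\,\PP(a+\sqrt vZ>0)>1 .
\end{equation}
Indeed, $y=-a/\sqrt v$ satisfies $w(y)=\sigma^{-2}<w(0)$, so that $y>0$. It then suffices to note that $w(y)=\PP(Z>y)-y\,\E(Z-y)_+$.

\begin{proof}[Proof of Theorem \ref{th:exist}.2]
Suppose that there are stable static solutions for a sequence $\lambda_n\to0$. By Lemma \ref{lem:apriori}, their means and variances have a limit point $(a,v)$ with $v>0$. Now $\Phi_{\lambda_n}(b)\to b_+$ uniformly, and $\Phi'_{\lambda_n}(b)\to\one_{\{b>0\}}$ boundedly for $b\ne0$. So $v=\sigma^2\E[(a+\sqrt vZ)_+^2]$ and $\sigma^2\PP(a+\sqrt vZ>0)\le1$. This contradicts \eqref{unstable}.
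\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}.3]
Consider a stationary solution which is not static, so that $c(0)>0$ in \eqref{decomp}. Since $\E[N_t|z]$ does not depend on $t$, we have $\Sp(\{0\})\ge\sigma^2\E[\E(N_0|z)^2]$. Hence $c(0)\le\sigma^2\E\Var(N_0|z)$.

Given $z$, the process is still stationary, so $\dot x_0$ and $\dot x_0N_0=\dot N_0$ have conditional mean zero. By \eqref{logeq},
$$\E[\eta_0N_0]=\E\Var(N_0|z)-\E\Cov(\tN_0,N_0|z)>c(0)/\sigma^2,$$
because $\tN_0$ is a strictly decreasing function of $N_0$. On the other hand, Gaussian integration by parts gives
$$\E[\eta_0N_0]=\int\E\chi(0,s)\,c(s)\,ds\le c(0)\,\E\pi_0,\qquad\E[zN_0]=\Sp(\{0\})\,\E\pi_0 .$$
Thus $\sigma^2\E\pi_0>1$, and then $\E[(z+\eta_0)N_0]>C(0)/\sigma^2=\E N_0^2$. By the second identity of \eqref{moments}, this forces $a<0$. Since $z+\eta$ has a symmetric law, \eqref{clock} yields $\E\pi_0\le\E\pi_0(z+\eta)=1/2$. Therefore $\sigma^2>2$.
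\end{proof}

\section{Properties of the fluctuating solutions}\label{sec:prop}

We fix a fluctuating solution and prove Theorem \ref{th:chaos}. Both assertions come from the strict stability of the plateau $C(\infty)$, which we establish first.

Given $z$, expand $N_t=\sum_{k\ge0}N^{(k)}_t$ in the Wiener chaoses of $\eta$, and set $\Sigma_k=\sigma^2\Sp_{N^{(k)}}$. Since $c(\tau)\to0$, the process $\eta$ is ergodic. So the atom of $\Sp_N$ at $0$ comes from $N^{(0)}=\E[N_0|z]$ alone, and \eqref{closure} splits into
\begin{equation}\label{split}
C(\infty)=\sigma^2\,\E\big[\E(N_0|z)^2\big]>0,\qquad\Sp_\eta=\sum_{k\ge1}\Sigma_k .
\end{equation}
By Lemma \ref{lem:gauss}(b), $\Sigma_1=T\,\Sp_\eta$ with
$$T(\omega)=\sigma^2\,\E\Big|\int\E[\chi(0,s)|z]\,e^{i\omega s}ds\Big|^2 .$$
As $\chi\ge0$, \eqref{chibound} gives $0\le T(0)-T(\omega)\le K\omega^2$.

\begin{lemma}\label{lem:gap}
We have $T(0)<1$.
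\end{lemma}

\begin{proof}
If $T(0)\ge1$, then \eqref{split} gives $\Sigma_2\le(1-T)\Sp_\eta\le K\omega^2\Sp_\eta$. Hence $\Sigma_2([-\delta,\delta])\le K\delta^2$. We show that this is impossible.

By Lemma \ref{lem:gauss}(b), $\Sigma_2$ is the image under $(\omega,\omega')\mapsto\omega+\omega'$ of the measure $T_2(\omega,\omega')\,\Sp_\eta(d\omega)\Sp_\eta(d\omega')$, where
$$T_2(\omega,\omega')=\frac{\sigma^2}2\,\E\Big|\iint\E[\chi_2(0;s,s')|z]\,e^{i\omega s+i\omega's'}ds\,ds'\Big|^2 .$$
This function is continuous, and $T_2(0,0)=\frac{\sigma^2}2\E[m''(a+z)^2]$ with $m(b)=\E N_0(b+\eta)$. The function $m$ is positive and strictly increasing on $\R$, so it is not affine. Since $z$ is nondegenerate, $T_2(0,0)>0$. Thus $T_2\ge1/K$ on a square $J^2$, with $J=[-\omega_0,\omega_0]$.

Moreover $\Sp_\eta(J)\ge\int(1-|\omega|/\omega_0)_+\,\Sp_\eta(d\omega)>0$, because this is the integral of $c\ge0$ against a Fej\'er kernel. For small $\delta$, cut $J$ into at most $K/\delta$ intervals $J_j$ of length at most $\delta$. By the symmetry of $\Sp_\eta$ and the Cauchy--Schwarz inequality,
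$$\Sigma_2([-\delta,\delta])\ge\frac1K\sum_j\Sp_\eta(J_j)\Sp_\eta(-J_j)\ge\frac\delta K\,\Sp_\eta(J)^2 .$$
Letting $\delta\to0$, we reach a contradiction.
\end{proof}

\subsection{Decay of the correlations}

Let $\eta'$ be an independent copy of $\eta$. We apply \eqref{interp} to the pairs $(h,h)$ and $(h,a+z+\eta')$. By \eqref{split}, after shifting the second coordinate by $\tau$,
$$c(\tau)=\sigma^2\int_0^1\!d\theta\iint\E[\chi^1(0,s)\chi^2(0,s')]\,c(\tau+s'-s)\,ds\,ds' .$$
Here $\chi^1,\chi^2$ are the responses associated with two copies of $h$ whose cross-covariance is $C(\infty)+\theta c(\tau+s'-s)$.

For $0<b<\sqrt\lambda$, let $Q_b(\tau)$ be the same integral with $e^{b(|s|+|s'|)}$ in place of $c(\tau+s'-s)$. As $\tau\to\infty$, the two copies become independent given $z$. By Lemma \ref{lem:gauss}(a),
$$Q_b(\tau)\to\sigma^2\,\E\Big[\Big(\int\E[\chi(0,s)|z]\,e^{b|s|}ds\Big)^2\Big],$$
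and this limit tends to $T(0)$ as $b\to0$. By Lemma \ref{lem:gap}, there exist $b>0$, $\tau_0$ and $\kappa<1$ such that $Q_b(\tau)\le\kappa$ for $\tau\ge\tau_0$.

Set $\gamma_j(\tau)=\min(e^{b|\tau|},j)$, so that $\gamma_j(\tau)\le e^{b|\tau-u|}\gamma_j(u)$. Then $\gamma_j(\tau)c(\tau)\le\kappa\sup(\gamma_jc)$ for $|\tau|\ge\tau_0$. Hence $\sup(\gamma_jc)\le e^{b\tau_0}c(0)$ for every $j$, and $c(\tau)\le Ke^{-b|\tau|}$.

\begin{remark}\label{rem:density}
It follows that $\Sp_\eta$ has a real-analytic density. This density is not identically zero, so it is positive a.e.
\end{remark}

\subsection{Positivity of the Lyapunov exponent}

For a bounded kernel $k$ on $\R^2$, set
$$\mathcal Lk(t,t')=\sigma^2\iint\E[\chi(t,s)\chi(t',s')]\,k(s,s')\,ds\,ds' .$$
This operator preserves positive semidefiniteness. We view $c$ as the kernel $c(s-s')$. By \eqref{number} and \eqref{split}, $\mathcal Lc$ has the spectral measure
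$$\sum_{k\ge1}k\,\Sigma_k\ge2\Sp_\eta-\Sigma_1\ge\vartheta\,\Sp_\eta,\qquad\vartheta:=2-T(0)>1 .$$
By induction, $\mathcal L^jc-\vartheta^jc$ is positive semidefinite, and so $\mathcal L^jc(0,0)\ge\vartheta^jc(0)$.

Let $\Xi_j$ be the composition of $j$ independent copies of the kernel $\sigma\chi$. Then $\mathcal L^j$ has the nonnegative kernel $\E[\Xi_j(t,s)\Xi_j(t',s')]$. Using $c\le c(0)$, Minkowski's inequality and stationarity, we get
$$\vartheta^{j/2}\le\Big\|\int\Xi_j(0,s)\,ds\Big\|_2\le\int_0^\infty\|\Xi_j(r,0)\|_2\,dr .$$
By \eqref{chibound} and independence,
$$\|\Xi_j(r,0)\|_2\le(\sigma\|N_0\|_2)^j\frac{r^{j-1}}{(j-1)!}\,e^{-2\sqrt\lambda\,r}.$$
The part of the integral over $r\ge r_0j$ is therefore at most $(\sigma\|N_0\|_2\,e^{-\sqrt\lambda\,r_0}/\sqrt\lambda)^j$. We fix $r_0$ so large that this is at most $1$. Finally, solving \eqref{tangent} by iteration gives $\sigma^2G(r,r)=\sum_{j\ge1}\|\Xi_j(r,0)\|_2^2$. Thus
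$$\sigma\int_0^{r_0j}\sqrt{G(r,r)}\,dr\ge\vartheta^{j/2}-1\qquad\text{for all }j\ge1,$$
whence $\Lambda\ge(\log\vartheta)/(2r_0)>0$. This completes the proof of Theorem \ref{th:chaos}.

\section{Convergence when $\lambda\to0$}\label{sec:limit}

We now prove Theorem \ref{th:limit}. Tightness is easy. The difficulty is that part of the relaxation of $C_n$, or all of it, could occur on time scales much shorter or much longer than $L_n$. Longer scales are excluded in Step 2 and shorter ones in Step 4. We pass to subsequences without further notice.

By Lemma \ref{lem:apriori} and \eqref{moments}, the variables $h^n_0$, $N^n_0$ and $\tN^n_0$ are bounded in every $L^p$. We may assume that $a_n\to a$, $C_n(0)\to q_0$ and $C_n(\infty)\to q_\infty>0$.

\medskip\noindent\textbf{Step 1: Tightness and identification of the limit.}
Set $Y^n_s=L_n^{-1}\log N^n_{L_ns}$. Let $H^n_s$, $U^n_s$ and $\tilde U^n_s$ be the integrals over $r\in[0,s]$ of $h^n_{L_nr}$, $N^n_{L_nr}$ and $\tN^n_{L_nr}$. By \eqref{logeq},
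$$Y^n_s=Y^n_0+H^n_s-U^n_s+\tilde U^n_s .$$
The increments of these processes over $[r,s]$ are $O(|s-r|)$ in every $L^p$, and $Y^n_0$ is bounded in $L^1$. By Kolmogorov's criterion, we may assume that $(Y^n,H^n,U^n,\tilde U^n,h^n_0)$ converges in law to some $(Y,H,U,\tilde U,h_*)$, for locally uniform convergence of the paths. The bound on increments passes to the limit, so $U$ and $\tilde U$ are absolutely continuous. The process $Y$ and the increments of $(H,U,\tilde U)$ are jointly stationary.

We may also assume that the spectral measures of $C_n(L_n\,\cdot)$ converge vaguely to a finite measure. Its Fourier transform $\hat C$ is continuous, and $C_n(L_n\,\cdot)\to\hat C$ as distributions. By monotonicity, $C_n(L_ns)\to\hat C(s)$ for every $s\ne0$, and
$$q_\infty\le\hat C(\infty)\le\hat C(0)\le q_0 .$$
Consequently $H_s=\int_0^s\hat h$, where $\hat h$ is a measurable stationary Gaussian process with mean $a$ and covariance $\hat C$. We write $\hat h=a+\hat z+\hat\eta$ as in \eqref{decomp}. Then $\Var\hat z=\hat C(\infty)>0$ and $\hat\eta$ is ergodic.

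Note that $1+Y^n_0=-L_n^{-1}\log\tN^n_0$. The moment bounds show that the four variables
$$(Y^n_0)_+,\qquad(1+Y^n_0)_-,\qquad|Y^n_0|\,N^n_0,\qquad|1+Y^n_0|\,\tN^n_0$$
have expectation $O(1/L_n)$. Hence $-1\le Y\le0$ and $\int|Y|\,dU=\int|1+Y|\,d\tilde U=0$. So $Y$ is a reflection of $\hat h$, and $U_s=\int_0^s\hat N$ with $\hat N=\hat h\one_{\{Y=0\}}\ge0$.

Passing to the limit in \eqref{closure}, integrated over time intervals, gives \eqref{limiteq} almost everywhere. It then holds everywhere, because a measurable stationary process in $L^2$ is $L^2$-continuous. Finally, $H_s/s\to a+\hat z\ne0$ a.s. as $|s|\to\infty$. By Lemma \ref{lem:refl}, the reflection is unique, so $Y$ is a function of $H$ which commutes with time shifts.

\medskip\noindent\textbf{Step 2: There is no longer time scale.}
For almost every $b$, the process $b+\hat\eta$ has a.s. a unique reflection. Let $\psi(b)$ and $\tilde\psi(b)$ be the means of the associated processes $u$ and $\tilde u$. By stationarity, $\psi(b)-\tilde\psi(b)=b$. By Lemma \ref{lem:refl}, $\psi$ is nondecreasing and $\tilde\psi$ is nonincreasing. Thus $\psi$ extends to a nonnegative $1$-Lipschitz function on $\R$. The ergodic theorem gives $U_r/r\to\psi(a+\hat z)$ and $H_r/r\to a+\hat z$ in $L^2$ as $r\to\infty$. In particular,
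\begin{equation}\label{plateau}
\hat C(\infty)=\sigma^2\,\E[\psi(a+\hat z)^2].
\end{equation}
By a diagonal argument, we can choose $r_n\to\infty$ so slowly that
$$\E\big|U^n_{r_n}/r_n-\psi(H^n_{r_n}/r_n)\big|\to0,\qquad C_n(L_n\sqrt{r_n})\to\hat C(\infty),\qquad C_n(L_nr_n^2)\to\hat C(\infty).$$
In view of Remark \ref{rem:density}, Proposition \ref{prop:stab} applies with $\ell_n=r_nL_n$ and $v=\hat C(\infty)$. It yields
\begin{equation}\label{slow}
\sigma^2\,\E[\psi'(a+\hat z)^2]\le1 .
\end{equation}
If $\hat C$ were constant, we would have $\hat\eta=0$ and $\psi(b)=b_+$. Then \eqref{plateau} and \eqref{slow} would contradict \eqref{unstable}. So $\hat C$ is not constant.

Let us show that $\Delta:=\hat C(\infty)-q_\infty$ vanishes. By \eqref{split}, $C_n(\infty)=\sigma^2\E[\E(\bar N^n|z_n)^2]$, where $z_n$ is the static component of $h^n$. Up to an error that vanishes in $L^2$, we may replace $\bar N^n$ by $\psi(\bar h^n)$. The variable $\bar h^n-a_n-z_n$ is independent of $z_n$ and its variance tends to $\Delta$. Let $z_1,z_2$ be independent centered Gaussian variables with variances $q_\infty$ and $\Delta$. We obtain $q_\infty=\sigma^2\E[\E(\psi(a+z_1+z_2)|z_1)^2]$. Subtracting this from \eqref{plateau},
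$$\Delta=\sigma^2\,\E\Var\big(\psi(a+z_1+z_2)\,\big|\,z_1\big).$$
Suppose that $\Delta>0$. Then $\psi$ is not constant and, being nonnegative, it is not affine. So the Gaussian Poincar\'e inequality is strict, and \eqref{slow} gives $\Delta<\sigma^2\Delta\,\E[\psi'(a+\hat z)^2]\le\Delta$, which is absurd. Hence $q_\infty=\hat C(\infty)$.

\medskip\noindent\textbf{Step 3: May's bound.}
The measures $p_n(du)=-dC_n(L_nu)$ converge vaguely on $(0,\infty)$ to $p=-d\hat C$. Let $\varphi\ge0$ be continuous on $\R$, with compact support in $(0,\infty)$. For $\delta>0$, set
$$\varphi_\delta(u)=\min_{|r|\le\delta}\varphi(u+r),\qquad g^n_u=\int_{L_nu}^{L_n(u+\delta)}\chi^n(t,L_nu)\,dt .$$
Restricting the domain of integration in \eqref{odd}, we get
\begin{equation}\label{restricted}
\int\varphi\,dp_n\ge\sigma^2\int\varphi_\delta(u)\,\E[g^n_0g^n_u]\,p_n(du).
\end{equation}
By \eqref{chi},
$$g^n_u\ge\exp\Big(-L_n\int_u^{u+\delta}e^{-L_n(1+Y^n_r)}dr\Big)\Big(1-e^{-L_n(U^n_{u+\delta}-U^n_u)}\Big).$$
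Use a Skorokhod representation of $(Y^n,U^n)$, and let $u_n\to u$. The right-hand side, taken at $u_n$, tends to $1$ on the event
$$E^\delta_u=\Big\{U_{u+\delta}>U_u,\ \min_{[u,u+\delta]}Y>-\tfrac12\Big\}.$$
Therefore $\liminf\E[g^n_0g^n_{u_n}]\ge\PP(E^\delta_0\cap E^\delta_u)$. We now use Fatou's lemma for varying measures \cite{Serfozo}: if $p_n\to p$ vaguely and $f_n\ge0$, then $\liminf\int f_n\,dp_n\ge\int\liminf_{n\to\infty,\,u'\to u}f_n(u')\,p(du)$. It turns \eqref{restricted} into
$$\int\varphi\,dp\ge\sigma^2\int\varphi_\delta(u)\,\PP(E^\delta_0\cap E^\delta_u)\,p(du).$$
By Lebesgue's differentiation theorem and stationarity, $U$ has a.s. the derivative $\hat N_u$ at any fixed $u$. This derivative is a.s. positive on $\{Y_u=0\}$, since $\PP(\hat h_u=0)=0$. So, a.s. on $\{Y_u=0\}$, the event $E^\delta_u$ occurs for all small $\delta$. Letting $\delta\to0$, we conclude that
$$\sigma^2\,\PP(Y_0=Y_u=0)\le1\qquad\text{for $p$-almost every }u .$$
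A covariance which is constant near $0$ is constant. By Step 2, the measure $p$ thus charges every interval $(0,\varepsilon)$. Let $u\to0$, and use the $L^2$-continuity of $\one_{\{Y_u=0\}}$. With $\rho=\PP(Y_0=0)$, we obtain $\sigma^2\rho\le1$. Note also that $\rho>0$, because $\E\hat N_0\ge(1+\mu)^{-1}$.

\medskip\noindent\textbf{Step 4: There is no shorter time scale.}
Set $V=q_0-\hat C(0)$. The pair $(h_*,H)$ is Gaussian, with $\E h_*=a$, $\Var h_*=q_0$ and $\Cov(h_*,H_s)=\int_0^s\hat C$. Hence $\xi=h_*-\hat h_0$ is centered with variance $V$. It is independent of $H$, and so of $Y$.

On $\{Y^n_0<-\delta\}$ we have $N^n_0\le\lambda_n^\delta$. By \eqref{moments},
$$\|N^n_0\|_2^2\le\|N^n_0\|_2\,\big\|(h^n_0)_+\one_{\{Y^n_0\ge-\delta\}}\big\|_2+o(1).$$
Letting $n\to\infty$ and then $\delta\to0$, we find
$$q_0/\sigma^2\le\E\big[(\hat h_0+\xi)_+^2\,\one_{\{Y_0=0\}}\big].$$
Suppose that $V>0$. Removing the positive part then strictly increases the right-hand side. Hence $q_0/\sigma^2<\E\hat N_0^2+\rho V=\hat C(0)/\sigma^2+\rho V$. This means that $V<\sigma^2\rho V$, contrary to Step 3. So $q_0=\hat C(0)$.

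\medskip\noindent\textbf{Step 5: End of the proof.}
The monotone functions $C_n(L_n\,\cdot)$ converge at every point of $[0,\infty]$ to the continuous function $\hat C$. The convergence is therefore uniform, which proves 1. It follows that $N^n_{L_ns}$ and $h^n_{L_ns}$ are approximated in $L^2$, uniformly in $n$, by the difference quotients of $U^n$ and $H^n$. Together with Step 1, this proves 2.

The first assertion of 3 is Step 3. For the second one, note that $\int_0^1\hat\eta$ is nondegenerate, since $\hat C-\hat C(\infty)$ is nonnegative, and positive at $0$. Given $\hat z$, both events $\{H_1>1\}$ and $\{H_1<-1\}$ thus have positive probability. The first one forces $U_1>0$ and the second one forces $\tilde U_1>0$. By ergodicity given $\hat z$, the process $Y$ spends a positive fraction of time at $0$ and at $-1$. Being continuous, it spends a positive time in $(-1,0)$, and hence, by ergodicity again, a positive fraction of time. \qed

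\section{Appendix}

The first lemma gathers the standard Gaussian facts used above. We refer to \cite[Chapter 2]{NP} for Wiener chaos. Formula \eqref{interp} is the classical interpolation going back to Slepian \cite{Slepian}.

\begin{lemma}\label{lem:gauss}
\begin{itemize}
\item[(a)] Consider Gaussian processes, or jointly Gaussian pairs of processes, whose coordinates are stationary with uniformly bounded means and variances, and regular with a common constant. If their means and covariances converge pointwise, then the expectation of every continuous functional on $\cE$ (or $\cE^2$) with polynomial growth converges.

\item[(b)] Let $h=\zeta+\xi$, where $\zeta$ and $\xi$ are independent regular processes and $\xi$ is centered with covariance $c$. Given $\zeta$, let $N^{(k)}_t$ be the projection of $N_t(h)$ on the $k$-th chaos of $\xi$. Then $\Sp_N=\sum_k\Sp_{N^{(k)}}$,
$$N^{(1)}_t=\int\E[\chi(t,s)|\zeta]\,\xi_s\,ds,\qquad N^{(2)}_t=\frac12\iint\E[\chi_2(t;s,s')|\zeta]\,\big(\xi_s\xi_{s'}-c(s-s')\big)\,ds\,ds',$$
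and
\begin{equation}\label{number}
\iint\E[\chi(t,s)\chi(t',s')]\,c(s-s')\,ds\,ds'=\sum_{k\ge1}k\,\E[N^{(k)}_tN^{(k)}_{t'}].
\end{equation}

\item[(c)] Let $(h^1,h^2)$ and $(k^1,k^2)$ be jointly Gaussian pairs whose four coordinates have the law of the same regular process. Let $\gamma_1(s,s')=\Cov(h^1_s,h^2_{s'})$ and $\gamma_0(s,s')=\Cov(k^1_s,k^2_{s'})$. Then
\begin{multline}\label{interp}
\E[N_t(h^1)N_{t'}(h^2)]-\E[N_t(k^1)N_{t'}(k^2)]\\
=\int_0^1\!d\theta\iint\E[\chi^{1,\theta}(t,s)\chi^{2,\theta}(t',s')]\,(\gamma_1-\gamma_0)(s,s')\,ds\,ds',
\end{multline}
where $\chi^{1,\theta},\chi^{2,\theta}$ are the responses associated with the Gaussian pair that has the same marginals and the cross-covariance $\theta\gamma_1+(1-\theta)\gamma_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Kolmogorov's criterion and stationarity, the H\"older norms of order $1/2$ on the intervals $[j,j+1]$ are bounded in every $L^p$, uniformly in $j$ and over the family. Summing over $j$ shows that the family is tight in $\cE$, with norms bounded in every $L^p$. The limit is identified by its finite-dimensional distributions.

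(b) By \eqref{pathbound} and \eqref{chibound}, $N_t$ and its first two derivatives have polynomial growth on $\cE$. The expressions of $N^{(1)}$ and $N^{(2)}$ are Stroock's formula. Identity \eqref{number} is the chaos expansion of the mean scalar product of two Malliavin derivatives. The spaces indexed by $k$ are orthogonal and invariant under time shifts, so the spectral measures add up.

(c) Take the two pairs independent, and let $a$ be their common mean. The pair with coordinates $a+\sqrt\theta\,(h^i-a)+\sqrt{1-\theta}\,(k^i-a)$ has the required law. Differentiate the expectation in $\theta$ and integrate by parts. The terms containing $\chi_2$ cancel because the marginal covariances agree, and the mixed terms give \eqref{interp}.
\end{proof}

\begin{lemma}\label{lem:refl}
Let $Y$ and $Y'$ be reflections of $k$ and $k'=k+b$, where $b\ge0$ is a constant. Assume that $b>0$, or that $\int_s^0k$ is unbounded as $s\to-\infty$. Then $Y\le Y'$, and a.e. $u\le u'$ and $\tilde u\ge\tilde u'$. In particular, the reflection of $k$ is unique when $\int_s^0k$ is unbounded as $s\to-\infty$.
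\end{lemma}

\begin{proof}
On $\{Y>Y'\}$ we have $Y>-1$ and $Y'<0$, so that $\dot Y\le k$ and $\dot Y'\ge k+b$ a.e. Hence $(Y-Y')_+$ is nonincreasing. If $Y_r>Y'_r$ for some $r$, then $Y>Y'$ on $(-\infty,r]$. For all $s<r$ we then get $\int_s^rk\ge-1$ and $\int_s^r(k+b)\le1$, which contradicts either assumption. Thus $Y\le Y'$. The other two inequalities follow from $u=k_+\one_{\{Y=0\}}$ and $\tilde u=k_-\one_{\{Y=-1\}}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{survey} I. Akjouj, M. Barbier, M. Clenet, W. Hachem, M. Ma\"ida, F. Massol, J. Najim and V. C. Tran. Complex systems in ecology: a guided tour with large Lotka--Volterra models and random matrices. arXiv:2212.06136.

\bibitem{AHMN} I. Akjouj, W. Hachem, M. Ma\"ida and J. Najim. Equilibria of large random Lotka--Volterra systems with vanishing species: a mathematical approach. arXiv:2302.07820.

\bibitem{APB} T. Arnoulx de Pirey and G. Bunin. Many-species ecological fluctuations as a jump process from the brink of extinction. \emph{Phys. Rev. X} 14 (2024), 011037. arXiv:2306.13634.

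\bibitem{Bunin} G. Bunin. Ecological communities with Lotka--Volterra dynamics. \emph{Phys. Rev. E} 95 (2017), 042414.

\bibitem{CMN} M. Clenet, F. Massol and J. Najim. Equilibrium and surviving species in a large Lotka--Volterra system of differential equations. arXiv:2205.00735.

\bibitem{CP} S. Cohen and F. Panloup. Approximation of stationary solutions of Gaussian driven stochastic differential equations. \emph{Stochastic Process. Appl.} 121 (2011), 2776--2801.

\bibitem{DV} M. D. Donsker and S. R. S. Varadhan. On a variational formula for the principal eigenvalue for operators with maximum principle. \emph{Proc. Nat. Acad. Sci. USA} 72 (1975), 780--783.

\bibitem{Galla} T. Galla. Dynamically evolved community size and stability of random Lotka--Volterra ecosystems. \emph{EPL} 123 (2018), 48004.

\bibitem{GHN} M.-Y. Gueddari, W. Hachem and J. Najim. Elliptic approximate message passing and an application to theoretical ecology. arXiv:2402.08271.

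\bibitem{KM} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959), 1141--1164.

\bibitem{May} R. M. May. Will a large complex system be stable? \emph{Nature} 238 (1972), 413--414.

\bibitem{NP} I. Nourdin and G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

\bibitem{OD} M. Opper and S. Diederich. Phase transition and $1/f$ noise in a game dynamical model. \emph{Phys. Rev. Lett.} 69 (1992), 1616--1619.

\bibitem{RBBC} F. Roy, G. Biroli, G. Bunin and C. Cammarota. Numerical implementation of dynamical mean field theory for disordered systems: application to the Lotka--Volterra model of ecosystems. \emph{J. Phys. A} 52 (2019), 484001. arXiv:1901.10036.

\bibitem{Serfozo} R. Serfozo. Convergence of Lebesgue integrals with varying measures. \emph{Sankhy\=a Ser. A} 44 (1982), 380--402.

\bibitem{Slepian} D. Slepian. The one-sided barrier problem for Gaussian noise. \emph{Bell System Tech. J.} 41 (1962), 463--501.

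\bibitem{SCS} H. Sompolinsky, A. Crisanti and H.-J. Sommers. Chaos in random neural networks. \emph{Phys. Rev. Lett.} 61 (1988), 259--262.

\end{thebibliography}

\end{document}
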